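\documentclass[letterpaper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark} \newtheorem{remark}{Remark}
\theoremstyle{definition} \newtheorem{ex}{Example}
\newtheorem*{defn}{Definition}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}

\title[Subvarieties above the Middle Dimension]{Chern Numbers, Complete Intersections and Dual Defects of Subvarieties above the Middle Dimension}
\author{Claude}
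\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
Let $X$ be a smooth complex subvariety of $\bbP^N$ of dimension $n$. Hartshorne's conjecture predicts the structure of $X$ when $n>2N/3$. We show that, in large dimension, several of its consequences already hold just above $N/2$. Fix $\eps>0$, and suppose that $n\geq(\frac12+\eps)N$ and that $n$ is large. If $X$ is cut out by quadrics, we prove that it is a complete intersection. If $X$ is cut out by equations of bounded degree, we prove that it has the Chern numbers of a complete intersection. If $X$ is any nonlinear smooth variety in this range, we prove that its dual variety is a hypersurface. The constant $\frac12$ is optimal in all three statements.

The proofs rest on the total positivity of a limit of Chern polynomials of normal bundles, and on the Riemann-Roch theorem for $X$ and for its conormal variety.
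\end{abstract}

\maketitle

\section{Introduction}
Let $X\subset\bbP^N$ be a smooth irreducible complex projective variety of dimension $n$ and codimension $r=N-n$. Hartshorne conjectured in \cite{Har} that $X$ is a complete intersection when $n>2r$. The topology of $X$ is restricted much earlier: by the theorems of Barth and Larsen, $X$ has the cohomology of $\bbP^N$ in degrees up to $n-r$. This leads to the question of how much of Hartshorne's prediction survives in the range $r<n\leq 2r$. Two cases of the conjecture have been studied in particular.

The first concerns varieties with equations of low degree. Bertram, Ein and Lazarsfeld proved that $X$ is a complete intersection if it is cut out by hypersurfaces of degree $d$ and $2rd\leq N$ \cite[Corollary 3]{BEL}. For $d=2$, Ionescu and Russo proved the conjecture in the whole range $n>2r$, and they classified the exceptions with $n=2r$ \cite{IR}.

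The second concerns the dual variety $X^\vee$, the set of hyperplanes tangent to $X$. The number $k=N-1-\dim X^\vee$ is called the \textit{dual defect} of $X$. It vanishes for nonlinear complete intersections, and the duality defect conjecture asserts that it vanishes for every nonlinear $X$ with $n>2r$. This was proved for $r=2$ by Ein \cite{Ein} and by Holme and Schneider \cite{HS}. For $r=3$ it was proved when $N$ is odd or $N\leq 201$ by Jorgenson \cite{Jor}, extending computations of Oaland. (See also \cite{Fed} for a recent account.)

All of these results stay in the range $n\geq 2r$. In this paper we determine the asymptotic threshold for both problems, which turns out to be $n=r$.

\begin{thm*}[Theorem~\ref{thm; equations}]
Fix $\eps>0$ and $d\geq2$. There is an $n_0$ with the following property. Suppose that $n\geq n_0$, that $r\leq(1-\eps)n$, and that $X$ is cut out as a scheme by hypersurfaces of degree at most $d$.
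\begin{enumerate}
\item $X$ is numerically a complete intersection of hypersurfaces of degree at most $d$.
\item If $rd\leq N$ and $X$ lies on no hypersurface of degree less than $d$, then $X$ is a complete intersection.
\item If $d=2$, then $X$ is a complete intersection.
\end{enumerate}
\end{thm*}
The meaning of (1) is given in \S\ref{S; numerical}. It implies that $X$ has the degree, the Hilbert polynomial and all the Chern numbers of one and the same complete intersection.

Our second result makes no assumption on the equations.

\begin{thm*}[Theorem~\ref{thm; defect}]
Fix $\eps>0$. There is an $n_0$ such that $X^\vee$ is a hypersurface for every nonlinear $X$ with $n\geq n_0$ and $r\leq(1-\eps)n$.
\end{thm*}

The Segre variety $\bbP^1\times\bbP^{n-1}\subset\bbP^{2n-1}$ has $r=n-1$ and violates both theorems, so the constant $1$ in the bound on $r/n$ is optimal. Some condition on $n$ is also necessary (see \S\ref{example}). Our proofs use compactness and give no value for $n_0$. In particular they leave the two conjectures open in small dimensions, and for $d\geq3$ we obtain in general only the numerical statement (1).

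The main tool is the Chern polynomial of $E=\calN_{X/\bbP^N}(-1)$. Holme \cite{Hol} and Jorgenson \cite{Jor} study it through the positivity of Schur classes and the linear recurrence satisfied by the Segre classes. Integrality conditions of Schwarzenberger type are classical in codimension two (cf.~\cite{HS}). These methods need every Chern class of $E$ to be a multiple of a power of the hyperplane class, which the Barth-Larsen theorem guarantees only when $n$ is at least about $3r$. We get around this by showing that the remaining Chern classes grow only exponentially in $n$, so that they are negligible on the scale $n^n$ of the problem.

After rescaling, the Chern polynomials converge to an entire function $e^{\gamma t}\prod_j(1+\alpha_jt)$; this is shown in \S\ref{S; limit}. If the limit has no zeros, the integrality of Euler characteristics forces $X$ to be numerically a complete intersection (\S\ref{S; rigidity}). For equations of bounded degree we rule out zeros in \S\ref{S; equations}. For varieties with positive dual defect we rule them out in \S\ref{S; defect}, using Kodaira vanishing on the conormal variety.

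\section{Chern Classes of the Normal Bundle}
\label{S; setup}
From now on we assume $1\leq r\leq n-2$. We write $h$ for the hyperplane class, $\calN$ for the normal bundle of $X$, and $E=\calN(-1)$. There is an exact sequence
\[
0\to\hat T\to\calO_X^{N+1}\to E\to0,
\]
where $\hat T$ is the bundle of affine tangent spaces. Hence $E$ is globally generated.

\subsection{The Barth-Larsen Range}
\begin{thm}[Barth, Larsen; see \cite{Lar} and {\cite[\S3.2]{Laz}}]
\label{thm; larsen}
We have $\pi_i(\bbP^N,X)=0$ for $i\leq n-r+1$. Hence $H^i(\bbP^N,\bbZ)\cong H^i(X,\bbZ)$ for $i\leq n-r$, and $\Pic X=\bbZ h$.
\end{thm}

Put $b=\lfloor(n-r)/2\rfloor$. For $z\in H^{2i}(X,\bbR)$ let $\langle z\rangle=\frac1{\deg X}\int_Xzh^{n-i}$. If $i\leq b$, then $z=\langle z\rangle h^i$. Define the classes $s_i(E)$ and $p_i(E)$ by
\[
\sum_is_i(E)t^i=\Big(\sum_i(-1)^ic_i(E)t^i\Big)^{-1},\qquad p_i(E)=i!\,\ch_i(E),
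\]
and set $c_i=\langle c_i(E)\rangle$, $s_i=\langle s_i(E)\rangle$, $p_i=\langle p_i(E)\rangle$. The self-intersection formula $c_r(\calN)=(\deg X)h^r$ reads
\begin{equation}
\label{eq; degree}
\deg X=c_0+c_1+\cdots+c_r.
\end{equation}

\begin{defn}
For a polynomial $\varphi(x)=\sum_i\varphi_ix^i$ of degree at most $b$, we define $\Tr\varphi=\sum_i\varphi_ip_i$. Here $p_0=r$.
\end{defn}

\begin{lemma}[Schwarzenberger conditions]
\label{lemma; integral}
If $\deg\varphi\leq b$ and $\varphi(\bbZ)\subset\bbZ$, then $\Tr\varphi\in\bbZ$.
\end{lemma}
\begin{proof}
By Theorem~\ref{thm; larsen}, a linear inclusion $\bbP^b\subset\bbP^N$ is homotopic to a continuous map $\iota\colon\bbP^b\to X$. In the topological $K$-group of $\bbP^b$ we can write $\iota^*E=\sum_\nu m_\nu\calO(\nu)$ with $m_\nu\in\bbZ$. Taking Chern characters gives $p_i=\sum_\nu m_\nu\nu^i$ for $i\leq b$. Hence $\Tr\varphi=\sum_\nu m_\nu\varphi(\nu)$.
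\end{proof}

\subsection{Positivity}
For a partition $\lambda$, let $S_\lambda(E)$ be the Schur class, normalized by $S_{(1^i)}(E)=c_i(E)$. The Schur classes of a globally generated bundle take effective cycles to classes of effective cycles \cite[Example 12.1.7]{Ful}. In particular $\langle S_\lambda(E)\rangle\geq0$.

\begin{lemma}
\label{lemma; logconcave}
The sequence $c_i^{1/i}$, $i\geq1$, is non-increasing. If $B\geq c_b^{1/b}$, and if $i_1,\dots,i_l>b$ have sum at most $n$, then
\[
0\leq\langle c_{i_1}(E)\cdots c_{i_l}(E)\rangle\leq B^{i_1+\cdots+i_l}.
\]
\end{lemma}
\begin{proof}
Let $Y\subset X$ be an irreducible subvariety of dimension $y$, and put $m_i=\int_Yc_i(E)h^{y-i}$. The bundle of lines in $\hat T|_Y$ is an irreducible subvariety of $Y\times\bbP^N$. If $\zeta$ is the hyperplane class of the second factor, then $m_i$ is the degree of $h^{y-i}\zeta^{n+i}$ on this subvariety. By the Khovanskii-Teissier inequalities \cite[\S1.6]{Laz}, the sequence $(m_i/m_0)^{1/i}$ is non-increasing for $1\leq i\leq y$. Taking $Y=X$ proves the first statement.

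For any $Y$ with $y\geq b$ we have $m_b=c_bm_0$, because $c_b(E)=c_bh^b$. Hence $m_i\leq B^i\deg Y$ for $b<i\leq y$. Apply this to the components of an effective cycle representing $c_{i_2}(E)\cdots c_{i_l}(E)$, and use induction on $l$.
\end{proof}

\subsection{Numerical Complete Intersections}
\label{S; numerical}
Let $R\subset H^*(X,\bbR)$ be the subring generated by $h$ and the Chern classes of $E$. It contains the Chern classes of $X$. It is already generated by $h$ and the $c_i(E)$ with $i>b$. We call $z\in R$ \textit{null} if $\int_Xzz'=0$ for all $z'\in R$. The null classes form a homogeneous ideal.

\begin{defn}
We say that $X$ is \textit{numerically a complete intersection} of multidegree $(d_1,\dots,d_r)$, where the $d_j$ are positive integers, if $c(\calN)-\prod_j(1+d_jh)$ is null.
\end{defn}

In this case $\deg X=\prod_jd_j$ by \eqref{eq; degree}. Every polynomial in $h$ and the Chern classes of $X$ then has the same integral as on a smooth complete intersection of that multidegree.

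\section{Limits of Chern Polynomials}
\label{S; limit}
\subsection{Admissible Sequences}
Both main theorems are proved by contradiction, starting from a sequence of counterexamples. We index the members of such a sequence by their dimension $n$, and we usually drop the index.

\begin{defn}
A sequence of smooth subvarieties with $n\to\infty$ is \textit{admissible} if there are constants $0<\eps<1$ and $D\geq1$ such that
\[
r\leq(1-\eps)n,\qquad\deg X\leq D^n,\qquad c_1\leq Dn,
\]
and if the limit $a_i=\lim c_i/n^i$ exists for every $i$. We call $f(t)=\sum_ia_it^i$ its \textit{limit function}.
\end{defn}

Lemma~\ref{lemma; logconcave} gives $c_i\leq c_1^i$. So any sequence satisfying the three inequalities has an admissible subsequence.

For large $n$ we have $b\geq\eps n/3$. By \eqref{eq; degree} we have $c_i\leq D^n$ for all $i$. Therefore Lemma~\ref{lemma; logconcave} applies with the constant
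\[
B=D^{3/\eps},
\]
which does not depend on $n$.

We write each characteristic class of $E$ as a formal polynomial in $h$ and the $c_i(E)$ with $i>b$, replacing $c_i(E)$ by $c_ih^i$ when $i\leq b$. Give a monomial $h^jc_{i_1}(E)\cdots c_{i_l}(E)$ the weight $B^{i_1+\cdots+i_l}$, and let $\|\cdot\|$ be the weighted $\ell^1$-norm on these polynomials. This norm is submultiplicative. By Lemma~\ref{lemma; logconcave},
\begin{equation}
\label{eq; norm}
|\langle P\rangle|\leq\|P\|
\end{equation}
for every homogeneous $P$ of degree at most $n$.

\subsection{Total Positivity}
We use the following form of Edrei's theorem.

\begin{thm}[Edrei \cite{Edr}]
\label{thm; edrei}
Let $a_0=1$, and let $a_i=0$ for $i<0$. If all minors of the matrix $(a_{j-i})_{i,j\geq0}$ are nonnegative, then
\[
\sum_ia_it^i=e^{\gamma t}\prod_{j\geq1}\frac{1+\alpha_jt}{1-\beta_jt},
\]
where $\gamma,\alpha_j,\beta_j\geq0$ and $\sum_j(\alpha_j+\beta_j)<\infty$.
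\end{thm}

The next proposition says that the degree bound excludes the factors $1-\beta_jt$. The counting argument is in the spirit of Vershik and Kerov \cite{VK}.

\begin{prop}
\label{prop; limit}
The limit function of an admissible sequence has the form
\[
f(t)=e^{\gamma t}\prod_{j\geq1}(1+\alpha_jt),\qquad\gamma\geq0,\quad\alpha_1\geq\alpha_2\geq\cdots\geq0,\quad\sum_j\alpha_j<\infty.
\]
The polynomials $f_n(t)=\sum_{i\leq b}c_i(t/n)^i$ converge to $f$ uniformly on compact subsets of $\bbC$.
\end{prop}
\begin{proof}
For $|\lambda|\leq b$ we have $S_\lambda(E)=S_\lambda h^{|\lambda|}$ with $S_\lambda\geq0$. Each minor of $(a_{j-i})$ is a limit of rescaled skew Schur numbers of $E$, and these are nonnegative combinations of the $S_\lambda$. So Theorem~\ref{thm; edrei} applies. We claim that
\begin{equation}
\label{eq; entire}
a_i\leq a_1^i/i!.
\end{equation}
This is clear if $a_1=0$, so we assume $a_1>0$.

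Let $\dim(\lambda/\mu)$ denote the number of standard tableaux of shape $\lambda/\mu$. Pieri's rule gives
\begin{equation}
\label{eq; pieri}
c_ic_1^{b-i}=\sum_{|\lambda|=b}\dim(\lambda/1^i)\,S_\lambda\qquad(0\leq i\leq b).
\end{equation}
Fix $i$ and $0<\eta<\eps/4$, and put $\ell=\lceil\eta n\rceil$. We split the sum according to the number of rows of $\lambda$.

Suppose $\lambda$ has at least $\ell$ rows. A standard tableau of shape $\lambda$ is determined by the entries in the top $\ell$ boxes of the first column and the relative order of the other entries. So $\dim(\lambda/1^i)\leq\dim\lambda\leq2^b\dim(\lambda/1^\ell)$. By \eqref{eq; pieri}, these $\lambda$ contribute at most
\[
2^bc_\ell c_1^{b-\ell}\leq(2D)^nc_1^{-\ell}\cdot c_1^b=o(c_1^b).
\]

Suppose $\lambda$ has fewer than $\ell$ rows. The formula of Okounkov and Olshanski \cite[(0.9), (0.14)]{OO} gives
\begin{align*}
\frac{\dim(\lambda/1^i)}{\dim\lambda}
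&=\frac{\sum_{j_1<\cdots<j_i}(\lambda_{j_1}+i-1)(\lambda_{j_2}+i-2)\cdots\lambda_{j_i}}{b(b-1)\cdots(b-i+1)}\\
&\leq\frac{(b+i\ell)^i}{i!\,b(b-1)\cdots(b-i+1)}.
\end{align*}
Since $\sum_\lambda\dim\lambda\cdot S_\lambda=c_1^b$, we obtain $a_i\leq a_1^i(1+3i\eta/\eps)^i/i!$. Letting $\eta\to0$ proves \eqref{eq; entire}.

Hence $f$ is entire, and all $\beta_j$ vanish. Given $\delta>0$, choose $j$ with $a_j<\delta^j$. By Lemma~\ref{lemma; logconcave}, for large $n$ we have $c_i\leq(\delta n)^i$ for all $i\geq j$. This gives the uniform convergence.
\end{proof}

Taking logarithms in Proposition~\ref{prop; limit}, we get
\begin{equation}
\label{eq; powersums}
\frac{p_1}n\to\gamma+\sum_j\alpha_j,\qquad\frac{p_i}{n^i}\to\sum_j\alpha_j^i\quad(i\geq2).
\end{equation}

\section{Limit Functions without Zeros}
\label{S; rigidity}
In this section we prove the rigidity statement on which both main theorems depend.

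\begin{thm}
\label{thm; rigidity}
If an admissible sequence has limit function $e^{\gamma t}$, then all its members of large dimension are numerically complete intersections.
\end{thm}

\begin{lemma}
\label{lemma; small}
Under this hypothesis, for each $\delta>0$ there is a constant $C_\delta$ such that $\|p_i(E)\|\leq C_\delta(\delta n)^i$ for all $i\geq1$ and all large $n$.
\end{lemma}
\begin{proof}
For a series $F=\sum_iF_it^i$ put $\|F\|_\delta=\sum_i\|F_i\|(\delta n)^{-i}$. This is again submultiplicative. Write the Chern polynomial of $E$ as $F'+F''$, where
\[
F'=f_n(nht),\qquad F''=\sum_{i>b}c_i(E)t^i.
\]
For large $n$, the functions $\log f_n$ and $1/f_n$ are holomorphic and uniformly bounded on $|t|\leq2/\delta$. By Cauchy's estimates, $\|\log F'\|_\delta$ and $\|1/F'\|_\delta$ are bounded. Moreover $\|F''\|_\delta\leq\sum_{i>b}(B/\delta n)^i\to0$. Hence
\[
\sum_{i\geq1}(-1)^{i-1}\frac{p_i(E)}it^i=\log F'+\log(1+F''/F')
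\]
has bounded norm. This gives $\|p_i(E)\|\leq C\,i(\delta n)^i$. Replacing $\delta$ by $\delta/2$ absorbs the factor $i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm; rigidity}]
Choose $0<\eta<\eps/9$, and then $0<\delta<\eta$, so small that
\begin{equation}
\label{eq; choice}
DB\cdot10^\eta(9\eta/\eps)^{\eps/3}<1,\qquad2\psi<\eta\log2,
\end{equation}
where $\psi=\int_0^1\log(1+\delta/x)\,dx$. Put $A=\lceil\eta n\rceil$. Throughout, $n$ is large.

By Lemma~\ref{lemma; small}, $|p_i|\leq n(\delta n)^i$ for $0\leq i\leq b$. So for any set $I$ of at most $b$ integers,
\begin{equation}
\label{eq; trace}
\Big|\Tr\prod_{\nu\in I}(x-\nu)\Big|\leq n\prod_{\nu\in I}(\delta n+|\nu|).
\end{equation}

\smallskip
\textit{Step 1. In degrees up to $b$, the class of $E$ is a combination of line bundles of small degree.}
Let $I_j=\{\nu\in\bbZ:-j/2<\nu\leq j/2\}$, a set of $j$ consecutive integers. The polynomial $\varphi_j=\frac1{j!}\prod_{\nu\in I_j}(x-\nu)$ takes integer values on $\bbZ$. We have
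\[
\frac1{j!}\prod_{0\neq\nu\in I_j}|\nu|\leq2^{1-j},\qquad\prod_{\nu=1}^n\Big(1+\frac{\delta n}\nu\Big)\leq e^{n\psi}.
\]
So \eqref{eq; trace} gives $|\Tr\varphi_j|\leq\delta n^22^{1-j}e^{2n\psi}$. By \eqref{eq; choice} this is less than $1$ when $j\geq A$. Lemma~\ref{lemma; integral} now shows that
\[
\Tr\varphi_j=0\qquad(A\leq j\leq b).
\]

For $\nu\in I_A$, let $L_\nu$ be the polynomial of degree $A-1$ that equals $1$ at $\nu$ and vanishes on the rest of $I_A$. It takes integer values on $\bbZ$, so $\mu_\nu=\Tr L_\nu$ is an integer. Its leading coefficient has absolute value at most $2^{A-1}/(A-1)!$. By \eqref{eq; trace},
\[
|\mu_\nu|\leq n\,\frac{(3A)^{A-1}}{(A-1)!}\leq n\,9^A.
\]
Every polynomial $\varphi$ of degree at most $b$ differs from $\sum_\nu\varphi(\nu)L_\nu$ by a linear combination of $\varphi_A,\dots,\varphi_b$. Hence $p_i=\sum_\nu\mu_\nu\nu^i$ for $0\leq i\leq b$. In other words, the class
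\[
U=[E]-\sum_{\nu\in I_A}\mu_\nu[\calO_X(\nu)]\in K(X)
\]
satisfies $\ch_i(U)=0$ for $i\leq b$.

\smallskip
\textit{Step 2. The class $\ch_i(U)$ is null for every $i$.}
Let $b<i\leq n$, and assume the claim in lower degrees. Since $\delta n\leq A$ and $eA/i\leq9\eta/\eps<1$, we have
\[
\|\ch_i(U)\|\leq\frac{C_\delta(\delta n)^i+An9^AA^i}{i!}\leq10^A\Big(\frac{eA}i\Big)^i\leq10^A\Big(\frac{9\eta}\eps\Big)^{\eps n/3}.
\]
Let $M$ be a monomial of degree $n-i$ in $h$ and the $c_j(E)$ with $j>b$. There is a class $V\in K(X)$ such that $\ch(V)$ lies in $R$ and equals $M$ plus terms of higher degree. Indeed, for the factor $h$ take $[\calO_X(1)]-1$. For the factor $c_j(E)$ take the $j$th $\gamma$-operation of $[E]-r$. Its Chern character is the $j$th elementary symmetric function of the $e^{x_l}-1$, where the $x_l$ are the Chern roots of $E$.

Since $\td(X)\in R$, the Riemann-Roch theorem and the inductive hypothesis give
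\[
\chi(X,U\cdot V)=\int_X\ch_i(U)\,M.
\]
The left side is an integer. By \eqref{eq; norm}, the right side has absolute value at most
\[
D^nB^n\cdot10^A(9\eta/\eps)^{\eps n/3},
\]
which is less than $1$ by \eqref{eq; choice}. So both sides vanish. The monomials $M$ span $R$ in degree $n-i$, and the claim follows.

\smallskip
\textit{Step 3. The multiplicities are nonnegative.}
By Step 2, $c(E)=\prod_\nu(1+\nu h)^{\mu_\nu}$ modulo null classes. Therefore the polynomial $c(t)=\sum_{i\leq r}c_it^i$ satisfies
\[
c(t)\equiv\prod_{0\neq\nu\in I_A}(1+\nu t)^{\mu_\nu}\pmod{t^{n+1}}.
\]
Take logarithmic derivatives, and multiply their difference by $c(t)\prod_{\nu\neq0}(1+\nu t)$. The result is a polynomial of degree less than $r+A\leq n$ that is divisible by $t^n$, so it is zero. Hence the congruence is an equality of rational functions.

As $c(t)$ is a polynomial, $\mu_\nu\geq0$ for $\nu\neq0$. Its coefficients are nonnegative, so it has no positive root, and $\mu_\nu=0$ for $\nu<0$. Its degree is at most $r$. Thus $c(t)=\prod_{j=1}^r(1+(d_j-1)t)$ for some positive integers $d_j$, and $c(\calN)-\prod_j(1+d_jh)$ is null.
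\end{proof}

\begin{remark}
Step 3 uses that the rank is less than the dimension. On $\bbP^n$ the bundle $T_{\bbP^n}(-1)$ is globally generated of rank $n$, and its Chern class $(1-h)^{-1}$ has a negative multiplicity.
\end{remark}

\section{Equations of Bounded Degree}
\label{S; equations}
\begin{thm}
\label{thm; equations}
Fix $\eps>0$ and $d\geq2$. There is an $n_0$ with the following property. Suppose that $n\geq n_0$, that $r\leq(1-\eps)n$, and that $X$ is cut out as a scheme by hypersurfaces of degree at most $d$.
\begin{enumerate}
\item $X$ is numerically a complete intersection of multidegree $(d_1,\dots,d_r)$ with all $d_j\leq d$.
\item If $rd\leq N$ and $X$ lies on no hypersurface of degree less than $d$, then $X$ is a complete intersection.
\item If $d=2$, then $X$ is a complete intersection.
\end{enumerate}
\end{thm}
\begin{proof}
The bundle $F=\calN^\vee(d)=E^\vee(d-1)$ is generated by the differentials of the forms of degree $d$ vanishing on $X$. Hence $c_1\leq r(d-1)$. Also $\deg X\leq d^r$, because $X$ is a component of the intersection of $r$ of these hypersurfaces.

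(1) Suppose there are examples of arbitrarily large dimension that are not numerically complete intersections. We may assume that they form an admissible sequence with $D=d$, and that $\langle c_i(F)\rangle/n^i$ converges for every $i$.

The Schur numbers of $F$ are nonnegative. As in the proof of Proposition~\ref{prop; limit}, Theorem~\ref{thm; edrei} applies to the limit of the Chern polynomials of $F$. Let $\alpha'_j$ and $\beta'_j$ be its parameters. Then
\[
\lim\frac{\langle p_3(F)\rangle}{n^3}=\sum_j(\alpha'_j)^3+\sum_j(\beta'_j)^3\geq0.
\]
On the other hand,
\[
\langle p_3(F)\rangle=r(d-1)^3-3(d-1)^2p_1+3(d-1)p_2-p_3.
\]
By \eqref{eq; powersums}, the same limit equals $-\sum_j\alpha_j^3$. Hence all $\alpha_j$ vanish, and Theorem~\ref{thm; rigidity} gives a contradiction.

So for large $n$ the variety $X$ is numerically a complete intersection. The polynomial $\sum_i\langle c_i(F)\rangle t^i=\prod_j(1+(d-d_j)t)$ has nonnegative coefficients. Hence $d_j\leq d$ for all $j$.

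(2) We have $-K_X=(N+1-\sum_jd_j)h$, which is ample. Let $m=\min_jd_j$, and let $Y\subset\bbP^N$ be a smooth complete intersection of multidegree $(d_1,\dots,d_r)$. By (1) and Kodaira vanishing on $X$ and on $Y$,
\[
h^0(\calO_X(m))=\chi(\calO_X(m))=\chi(\calO_Y(m))=h^0(\calO_Y(m))<\binom{N+m}N.
\]
So $X$ lies on a hypersurface of degree $m$. Therefore all $d_j$ equal $d$, and $\det F$ is trivial.

Choose $r$ forms of degree $d$ vanishing on $X$ whose differentials are independent at one point of $X$. Their wedge product is a nonzero section of $\det F$, so they are independent at every point. Thus $X$ is an open and closed subscheme of their common zero scheme. That scheme is connected because $r<N$, so it equals $X$.

(3) Replace $\bbP^N$ by the linear span of $X$. This preserves the hypotheses, and $2r\leq N$. Unless $X$ is linear, (2) applies.
\end{proof}

\section{The Dual Defect}
\label{S; defect}
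\subsection{The Conormal Variety}
Let $X$ be nonlinear with dual defect $k$. Its conormal variety $Z\subset X\times\bbP^{N\vee}$ is the bundle of lines in $E^\vee$, and it has dimension $N-1$. Let $\xi$ be the pullback of the hyperplane class of $\bbP^{N\vee}$. The polar degrees of $X$ are
\begin{equation}
\label{eq; polar}
\int_Zh^i\xi^{N-1-i}=\deg X\cdot s_{n-i}.
\end{equation}
Since $Z$ maps onto $X^\vee$, we have $s_{n-i}=0$ for $0\leq i<k$. By the reflexivity theorem, a general fiber of $Z\to X^\vee$ is a linear space $\bbP^k\subset X$. By Zak's theorem on tangencies, $k\leq r-1$ (see \cite[\S3.4]{Laz}).

The first formula in the next lemma is due to Ein \cite{Ein}. Degree bounds for Fano manifolds with semistable tangent bundle are known (cf.~\cite{RC}), and we include the short argument that we need.

\begin{lemma}
\label{lemma; fano}
Assume $k>0$. Then:
\begin{enumerate}
\item $c_1=(n-k)/2$ and $K_Z=-(k+1)h-r\xi$;
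\item $\chi(Z,\calO(-h+t\xi))=0$ for all integers $t$;
\item $\deg X\leq2\cdot4^n$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We have $K_X=(c_1-n-1)h$, and so $K_Z=(2c_1-n-1)h-r\xi$. Restricting to a general fiber $\bbP^k$ gives $2c_1-n-1=-k-1$.

(2) For $t\geq0$ we have $-h+t\xi=K_Z+kh+(t+r)\xi$, and $kh+(t+r)\xi$ is ample. So the higher cohomology vanishes. There are no sections either, since the line bundle restricts to $\calO(-1)$ on a general fiber. The Euler characteristic is a polynomial in $t$, so it vanishes identically.

(3) The variety $X$ is Fano, it is covered by lines, and its Picard group is generated by the very ample class $h$. Its index is $(n+k+2)/2>(n+1)/2$. By a theorem of Hwang \cite[Theorem 2.11]{Hwa}, the tangent bundle of such a variety is stable. Hence $\Sym^j\Omega_X$ is semistable. Measuring slopes by $\langle c_1\rangle/\operatorname{rank}$, its slope is at most $-j/2$.

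Let $q>0$ and $W=H^0(\calO_X(q))$. Let $\calF^j\subset W\otimes\calO_X$ be the kernel of the map to principal parts of order $j-1$, with $\calF^0=W\otimes\calO_X$. Then $\calF^j=0$ for large $j$, and $\calF^j/\calF^{j+1}$ is a subsheaf of $\Sym^j\Omega_X(q)$. Let $\rho_j$ be its rank. Adding first Chern classes gives
\[
0\leq\sum_j\rho_j(q-j/2),\qquad\sum_j\rho_j=\dim W.
\]
Hence $\sum_{j>4q}\rho_j\leq\frac12\dim W$. It follows that
\[
\dim W\leq2\sum_{j\leq4q}\rho_j\leq2\binom{n+4q}n.
\]
Letting $q\to\infty$ gives the bound.
\end{proof}

\subsection{The Last Polar Degrees}
We now consider an admissible sequence whose limit function has a zero. Put $\alpha=\alpha_1>0$, and let $w$ be the number of indices $j$ with $\alpha_j=\alpha$.

\begin{lemma}
\label{lemma; end}
After passing to a subsequence, there are positive numbers $\lambda_n$ and a nonzero polynomial $\sigma$ of degree less than $w$ such that
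\[
\frac{(\alpha n)^is_{n-i}}{\lambda_n}\to\sigma(i)\qquad\text{for every }i\geq0.
\]
\end{lemma}
\begin{proof}
Put $\hat s_j=s_j/(\alpha n)^j$. The definition of the Segre classes gives
\[
f_n(-t/\alpha)\sum_{j\leq n}\hat s_jt^j\equiv1+\sum_{j\leq n}u_jt^j\pmod{t^{n+1}},
\]
where
\[
u_j=-(\alpha n)^{-j}\sum_{b<i\leq j}(-1)^i\langle c_i(E)s_{j-i}(E)\rangle.
\]
For large $n$ we have $\|c_i(E)\|\leq(Dn)^i$ for all $i$, and hence $\|s_j(E)\|\leq2(3Dn)^j$. Since $\alpha\leq a_1\leq D$, inequality \eqref{eq; norm} gives
\[
|u_j|\leq4(3D/\alpha)^n\big(B/(3Dn)\big)^b.
\]
As $b\geq\eps n/3$, the polynomials $\sum_ju_jt^j$ tend to $0$ uniformly on compact sets.

Write $f(-t/\alpha)=(1-t)^wg(t)$. Choose $\rho>1$ such that $g$ has no zero on $|t|\leq\rho$. By Hurwitz's theorem, $f_n(-t/\alpha)=P_n(t)g_n(t)$, where $P_n=\prod_{l=1}^w(1-z_{l,n}t)$, each $z_{l,n}\to1$, and $g_n\to g$ uniformly near this disc. Divide by $P_n$ with remainder:
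\[
\frac{1+\sum_ju_jt^j}{g_n}=Q_n+P_nG_n,\qquad\deg Q_n<w.
\]
The $G_n$ are holomorphic and uniformly bounded on the disc. The $Q_n$ converge to the Taylor polynomial of $1/g$ at $t=1$ of order $w-1$, which is nonzero. Writing $Q_n/P_n=\sum_jy_jt^j$, we get
\[
\hat s_j=y_j+O(\rho^{-j})\qquad(j\leq n),
\]
uniformly in $n$ and $j$.

The vectors $Y_j=(y_j,y_{j-1},\dots,y_{j-w+1})$ satisfy $Y_{j+1}=M_nY_j$ for $j\geq w-1$. Here $M_n$ is a companion matrix with eigenvalues $z_{l,n}$, so it converges to a unipotent matrix $M$. The vector $Y_{w-1}$ has a nonzero limit. Fix $1<\rho'<\rho$, and choose a norm on $\bbC^w$ for which $M^{-1}$ has operator norm less than $\rho'$. The same then holds for $M_n^{-1}$ when $n$ is large. Thus $|Y_n|$ is at least a positive constant times $(\rho')^{-n}$, and $\rho^{-n}=o(|Y_n|)$.

Along a subsequence, $Y_n/|Y_n|$ converges to a vector $Y\neq0$. Then $\hat s_{n-i}/|Y_n|$ converges to the first coordinate $\sigma(i)$ of $M^{-i}Y$. This is a polynomial in $i$ of degree less than $w$. It is nonzero because $Y=(\sigma(0),\dots,\sigma(w-1))$. Take $\lambda_n=(\alpha n)^n|Y_n|$.
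\end{proof}

\subsection{Vanishing of the Dual Defect}
\begin{thm}
\label{thm; defect}
Fix $\eps>0$. There is an $n_0$ such that $X^\vee$ is a hypersurface for every nonlinear $X$ with $n\geq n_0$ and $r\leq(1-\eps)n$.
\end{thm}
\begin{proof}
Suppose there are counterexamples of arbitrarily large dimension. By Lemma~\ref{lemma; fano}, we may assume that they form an admissible sequence with $D=5$.

Assume first that all $\alpha_j$ vanish. By Theorem~\ref{thm; rigidity}, for large $n$ the number $s_n$ is the coefficient of $t^n$ in $\prod_j(1-(d_j-1)t)^{-1}$, where the $d_j$ are positive integers. Since $\sum_j(d_j-1)=c_1=(n-k)/2>0$, we get $s_n>0$. This contradicts $k>0$.

So $\alpha=\alpha_1>0$, and we take $w$ and $\sigma$ as in Lemma~\ref{lemma; end}. We have $s_{n-i}=0$ for $i<k$, while $\sigma$ has fewer than $w$ roots. Hence $k<w$ for large $n$. In particular $k$ is bounded.

\smallskip
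\textit{Step 1. Linear relations among the polar degrees.}
Let
\[
\omega(y)=\log\frac{y/2}{\sinh(y/2)},
\]
so that $y/(1-e^{-y})=e^{y/2+\omega(y)}$. In $K(Z)$ the Euler sequences give
\[
T_Z=(N+1)\calO(h)-E(h)+E^\vee(\xi)-2\calO.
\]
By Lemma~\ref{lemma; fano}(2) and the Riemann-Roch theorem, the class $e^{-h}\td(Z)$ has integral zero against every power of $\xi$. This remains true after multiplying it by any power series in $\xi$. We multiply by $e^{-r\xi/2-r\omega(\xi)}$ and use Lemma~\ref{lemma; fano}(1). The result is that $\int_Z\xi^me^\Lambda=0$ for all $m\geq0$, where
\[
\Lambda=\frac{k-1}2h+(N+1)\omega(h)+\sum_{l=1}^r\big(\omega(\xi-x_l)-\omega(\xi)-\omega(h+x_l)\big)
\]
and the $x_l$ are the Chern roots of $E$.

Fix $m$, and let $n$ be so large that $m\leq b$. Substituting $\sum_lx_l^i=p_ih^i$, we write the part of $e^\Lambda$ of degree $m$ as $\sum_iA_{m,i}h^i\xi^{m-i}$ with $A_{m,i}\in\bbR$. Multiplying by $\xi^{N-1-m}$ and using \eqref{eq; polar}, we get
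\begin{equation}
\label{eq; relations}
\sum_{i=0}^mA_{m,i}\,s_{n-i}=0.
\end{equation}

\smallskip
\textit{Step 2. The limit of the relations.}
Substitute $\xi=u$ and $h=uT/(\alpha n)$. Then $A_{m,i}(\alpha n)^{-i}$ is the coefficient of $u^mT^i$ in $e^\Lambda$. Put $\theta_j=\alpha_j/\alpha\in[0,1]$. Recall that $k$ is bounded, that $N<2n$, and that $\omega(y)=O(y^2)$. By \eqref{eq; powersums}, $\Lambda$ converges coefficientwise to
\[
\Lambda_\infty(u,T)=-\frac\gamma\alpha\,uT\,\omega'(u)+\sum_j\big(\omega(u-\theta_juT)-\omega(u)-\omega(\theta_juT)\big).
\]
Let $\Phi=e^{\Lambda_\infty}$. Write
\[
\sigma(i)=\sum_{l=0}^v\sigma_l\,i(i-1)\cdots(i-l+1),\qquad\sigma_v\neq0,\quad v<w.
\]
Divide \eqref{eq; relations} by $\lambda_n$ and let $n\to\infty$. The resulting identities, for all $m$, say that
\begin{equation}
\label{eq; ode}
\sum_{l=0}^v\sigma_l\,\frac{\partial^l\Phi}{\partial T^l}(u,1)=0
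\end{equation}
as a power series in $u$.

The function $\omega$ is holomorphic on $|\operatorname{Im}y|<2\pi$. Its derivative $\omega'(y)=\frac1y-\frac12\coth\frac y2$ is bounded on $|\operatorname{Im}y|\leq\pi$, and tends there to $-\frac12$ as $\operatorname{Re}y\to+\infty$. Since $\sum_j\theta_j<\infty$, the function $\Phi$ is holomorphic wherever $|\operatorname{Im}u|$ and $|\operatorname{Im}(uT)|$ are less than $\pi/2$. Hence \eqref{eq; ode} holds for all real $u$.

\smallskip
\textit{Step 3. The contradiction.}
Put $T=1+\tau/u$ with $|\tau|\leq1$, and let $u\to+\infty$. We compute the limit of $\Lambda_\infty(u,1+\tau/u)-\Lambda_\infty(u,1)$ term by term.
\begin{enumerate}
\item The first term contributes $\gamma\tau/(2\alpha)$.
\item An index with $\theta_j<1$ contributes $\theta_j\tau$.
\item Each of the $w$ indices with $\theta_j=1$ contributes $\omega(\tau)+\tau/2$.
\end{enumerate}
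The $j$th summand is $O(\theta_j)$ uniformly in $u$ and $\tau$, so we may add these limits. With $\kappa=\gamma/(2\alpha)+\sum_{\theta_j<1}\theta_j\geq0$, we obtain
\[
\frac{\Phi(u,1+\tau/u)}{\Phi(u,1)}\longrightarrow e^{\kappa\tau}\Big(\frac\tau{1-e^{-\tau}}\Big)^w=:\sum_l\kappa_l\tau^l
\]
uniformly for $|\tau|\leq1$.

By Riemann-Roch on $\bbP^{w-1}$, the coefficient of $\tau^{w-1}$ in $e^{y\tau}\big(\tau/(1-e^{-\tau})\big)^w$ is
\[
\frac{(y+1)(y+2)\cdots(y+w-1)}{(w-1)!}.
\]
All coefficients of this polynomial in $y$ are positive. So the first $w$ Taylor coefficients of $\big(\tau/(1-e^{-\tau})\big)^w$ are positive, and $\kappa_l>0$ for $l<w$.

By Cauchy's formula,
\[
\frac{\partial^l\Phi}{\partial T^l}(u,1)=\Phi(u,1)\,u^l\big(l!\,\kappa_l+o(1)\big).
\]
Divide \eqref{eq; ode} by $\Phi(u,1)u^v$ and let $u\to+\infty$. We get $\sigma_v\,v!\,\kappa_v=0$, which is false.
\end{proof}

\subsection{Examples}
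\label{example}
We close with the varieties that limit Theorems~\ref{thm; equations} and~\ref{thm; defect}.

\begin{ex}
For $n\geq3$, the Segre variety $\bbP^1\times\bbP^{n-1}\subset\bbP^{2n-1}$ has $r=n-1$. It is cut out by quadrics and has dual defect $n-2$. Since $s_n=0$ and $c_1>0$, it is not even numerically a complete intersection. So neither theorem holds with $\eps=0$.
\end{ex}

\begin{ex}
Assuming Picard number one does not improve the constant in Theorem~\ref{thm; defect}. For $l\geq2$, the Grassmannian $G(2,2l+1)$ has dimension $n=4l-2$ and dual defect $2$. Its secant variety has dimension $2n-3$, so it projects isomorphically into $\bbP^{2n-3}$. Every hyperplane tangent to the image is tangent along a locus of dimension at least $2$. This gives dual defective varieties of Picard number one with $r=n-3$, in arbitrarily large dimension.
\end{ex}

\begin{ex}
The Grassmannian $G(2,5)\subset\bbP^9$ and the spinor tenfold in $\bbP^{15}$ have $n=2r$. They are cut out by quadrics and have dual defects $2$ and $4$. So the condition $n\geq n_0$ cannot be dropped. By Theorems~\ref{thm; equations} and~\ref{thm; defect}, these two examples do not belong to an infinite series: for each $\eps>0$, the dual defective varieties with $r\leq(1-\eps)n$ have bounded dimension, and so do the varieties in this range that are cut out by quadrics and are not complete intersections.
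\end{ex}

\end{document}
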